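\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\title[Minimal Lagrangian Surfaces in K\"ahler--Einstein Surfaces]{Minimal Lagrangian Surfaces and the Homology of K\"ahler--Einstein Surfaces of Negative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
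\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We prove that every compact K\"ahler--Einstein surface of negative scalar curvature contains closed branched minimal Lagrangian surfaces, and that every integral homology class on which the K\"ahler form vanishes is a sum of classes of such surfaces. This settles, for negative scalar curvature, the existence problem which Schoen and Wolfson approached by minimising area among Lagrangians. We start from Donaldson's approximately holomorphic curves for the real part of a root of a pluricanonical form. These are deformed first into exact special Lagrangians in a cover of the complement of the pluricanonical divisor, and then into minimal Lagrangians. For a torsion-free cocompact lattice in $PU(2,1)$, it follows that the holonomies of equivariant branched minimal Lagrangian surfaces in $\CH^2$ generate all the second homology of Toledo invariant zero.
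\end{abstract}
\maketitle

\section{Introduction.}

An oriented Lagrangian surface in a K\"ahler surface $(X,\omega_X)$ determines a unit section $f$ of the canonical bundle $K_X$ along the surface, called its Lagrangian angle. The surface is minimal precisely when
\begin{equation}\label{eq:parallel}
\nabla f=0.
\end{equation}
This forces the Ricci form to vanish on the surface, so the natural setting for the equation is a K\"ahler--Einstein manifold \cite{Br}. In the complex hyperbolic plane it reduces to a scalar equation of \c{T}i\c{t}eica type,
\begin{equation}\label{eq:titeica}
\partial_z\partial_{\bar z}\log(s^2)=|Q|^2s^{-4}+s^2,
\end{equation}
relating the induced metric $2s^2|dz|^2$ to a holomorphic cubic differential $Q\,dz^3$.

Loftin and McIntosh \cite{LM} solved \eqref{eq:titeica} on closed surfaces for small $Q$, and obtained closed minimal Lagrangians in the quotients of $\CH^2$ by surface groups near the $\R$-Fuchsian ones. They asked what happens outside this perturbative range, and pointed to the work of Schoen and Wolfson \cite{SW}. Behind both papers is a general existence problem: \emph{which homology classes of a K\"ahler--Einstein surface are carried by minimal Lagrangians?} A class $A$ is represented by a Lagrangian cycle if and only if $[\omega_X]\cdot A=0$ \cite[Proposition 2.1]{SW}. We show that for compact $X$ of negative scalar curvature nothing more is needed.

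By a \emph{branched minimal Lagrangian immersion} we mean a nonconstant, weakly conformal, harmonic map $\varphi$ from a connected Riemann surface with $\varphi^*\omega_X=0$. The following is proved below as Theorem \ref{thm:main}.

\begin{thm}\label{thm:intro}
Let $(X,\omega_X)$ be a compact K\"ahler--Einstein surface of negative scalar curvature.
\begin{itemize}
\item There is a branched minimal Lagrangian immersion of a closed Riemann surface into $X$.
\item For every $A\in H_2(X;\Z)$ with $[\omega_X]\cdot A=0$, there are finitely many such immersions $\varphi_i:\Sigma_i\to X$ with $A=\sum_i(\varphi_i)_*[\Sigma_i]$.
\end{itemize}
\end{thm}

By the theorem of Aubin and Yau, this applies to every smooth projective surface with ample canonical bundle. Some hypothesis on the curvature is necessary, since both statements fail for suitable flat tori (Remark \ref{rem:torus}).

Two lines of earlier work are closest to this result. The first is variational. Schoen and Wolfson minimise area among Lagrangian surfaces, and prove that the Lagrangian homology is generated by minimisers with finitely many branch points and conical points \cite[Theorem 8.1]{SW}. Such a minimiser is a minimal surface when it has no conical points, and the conclusion of Theorem \ref{thm:intro} appears in conditional form in \cite[Proposition 8.3]{SW}. However, Wolfson \cite{Wo} and Micallef--Wolfson \cite{MW} showed that conical points do occur in K\"ahler--Einstein surfaces.\footnote{The preprint \cite{note} asserts the existence statement for all K\"ahler--Einstein surfaces, as a consequence of the regularity of minimisers. That regularity is contradicted by these examples, and the statement in that generality by Remark \ref{rem:torus}.}

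The second is deformation theory. Y.-I.~Lee \cite{Lee} proved that if a class is represented by a union of branched minimal Lagrangians for one negative K\"ahler--Einstein metric, then it remains so when the K\"ahler--Einstein structure is deformed; see also Lotay--Pacini \cite{LP}. This needs a surface to start from, and the known constructions use special features of $X$: an antiholomorphic involution \cite{Br}, a locally symmetric metric \cite{Sch,LM,HLL,LMN}, or closeness to a degeneration \cite{Ru,BiR}. For K3 surfaces, where hyperk\"ahler rotation is available, the corresponding problem is studied in \cite{LLS}. To our knowledge, even the first statement of Theorem \ref{thm:intro} was not known in general.

Our proof imitates hyperk\"ahler rotation on a surface which has no hyperk\"ahler metric. Take a section of $K_X^m$ with smooth divisor $D$. Its $m$-th root is a holomorphic symplectic form $\sigma$ on a cyclic cover $W$ of $X\setminus D$. There are three stages.
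\begin{enumerate}
\item We apply Donaldson's construction \cite{Do} to a modification of $\Re\sigma$. This gives compact surfaces in $W$ on which a K\"ahler form and $\Im\sigma$ almost vanish. A Poincar\'e inequality on these surfaces lets us perturb the two forms so that they vanish exactly (Section \ref{sec:initial}).
\item We deform the forms back to $dd^c\Psi$ and $\Im\sigma$, where $\Psi$ is a rapidly growing K\"ahler potential, and then shrink the periods of $d^c\Psi$ to zero. The quantity $\int\Psi\Re\sigma$ keeps the surfaces away from $D$. The result is a union of exact special Lagrangians in $W$ (Sections \ref{sec:cover} and \ref{sec:exact}).
\item After a small perturbation, these solve \eqref{eq:parallel} for some Hermitian metric of positive curvature on $K_X$. We deform that metric to the K\"ahler--Einstein one. The sign of the curvature gives a maximum principle, which bounds the area along the way (Section \ref{sec:main}).
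\end{enumerate}
Sections \ref{sec:curves} and \ref{sec:cont} set up a continuity method which serves for all the deformations. Its outline, in which a union of surfaces is followed through degenerations under an area bound, is that of \cite{Lee}, although we use pseudoholomorphic curves in place of stable minimal surfaces. That special Legendrian surfaces are pseudoholomorphic is well known (see, for example, \cite{BR}), and our linearised operator is a version of those of Oh \cite{Oh} and McLean \cite{McL}. The device which keeps Donaldson's surfaces off $D$ comes from Auroux--Gayet--Mohsen \cite{AGM}.

The theorem concerns homology classes only. We obtain no bound on the genus, and we do not claim that the representatives are connected, unbranched or area minimising. It would be interesting to know whether $X$ always contains infinitely many distinct minimal Lagrangian surfaces.

\medskip\noindent
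\textbf{Notation.} For an almost complex structure $J$ we write $d^c_Jv=-dv\circ J$, and we drop the subscript for the complex structure of $X$ or $W$. On a Riemann surface $(\Sigma,j)$ we put $*\beta=-\beta\circ j$ for a $1$-form $\beta$, and $|\beta|^2$ under an integral sign means $\beta\wedge*\beta$. In estimates, $c$ and $C$ are positive constants which may change from line to line. We assume $X$ is connected, and scale the metric so that its Ricci form is $-\omega_X$.

\section{Legendrian curves.}\label{sec:curves}

\subsection{Triples of $2$-forms.}
A triple $(\omega,\tau,\mu)$ of $2$-forms on a real $4$-dimensional vector space is \emph{definite} if it spans a $3$-dimensional space on which the wedge product is definite. This span is then the space of self-dual forms for some metric and orientation. It follows that there is a unique complex structure $J$ which is tamed by $\tau$ and for which $\omega$ and $\mu$ are anti-invariant. Its complex lines are exactly the planes on which $\omega$ and $\mu$ vanish. It is compatible with $\tau$ when $\tau\wedge\omega=\tau\wedge\mu=0$. Since the anti-invariant forms make up a plane,
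\begin{equation}\label{eq:rho}
\mu=b\,\omega+\rho\,\omega(\cdot,J\cdot)
\end{equation}
for real numbers $b$ and $\rho\ne0$. We call the triple \emph{positive} if $\rho>0$. Positivity is preserved along paths of definite triples. The basic example is
\begin{equation}\label{eq:standard}
\omega=dx_1\wedge dy_1+dx_2\wedge dy_2,\qquad \tau+i\mu=\rho\,dz_1\wedge dz_2
\end{equation}
on $\C^2$. Here $J\partial_{x_1}=\partial_{x_2}$, $J\partial_{y_1}=-\partial_{y_2}$ and $b=0$. In particular, a K\"ahler form and a nonzero $(2,0)$-form always give a positive triple.

\subsection{Structures and curves.}
Let $Y\to M$ be a principal circle bundle over a $4$-manifold, with infinitesimal generator $R$. A \emph{structure} $S=(\alpha,\Omega)$ consists of a connection form $\alpha$, with $\alpha(R)=1$, and a complex $2$-form $\Omega=\tau+i\mu$ on $Y$, with $\iota_R\Omega=0$. We put $\omega=-d\alpha$, and require $(\omega,\tau,\mu)$ to be a positive triple on $\ker\alpha$. Only two types of structure will be used.
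\begin{itemize}
\item \emph{Closed type.} Here $Y=M\times\R/\ell\Z$ with $\ell>0$ rational, $\alpha=d\vartheta-\lambda$ for a $1$-form $\lambda$ on $M$, and $\Omega$ is a closed form on $M$. We also write $S=(\lambda,\Omega)$, and we set $\kappa=0$.
\item \emph{Twisted type.} Here $M$ is compact and $L_R\Omega=i\kappa\Omega$ for a function $\kappa>0$.
\end{itemize}
A \emph{path} is a smooth one-parameter family of structures of one type on a fixed bundle. In the closed type we require the derivative $\dot\mu$ to be exact.

A \emph{curve} is a nonconstant smooth map $f:\Sigma\to Y$ from a closed connected Riemann surface with
\[
f^*\alpha=0,\qquad df\circ j=J\circ df.
\]
An immersion with $f^*\alpha=f^*\mu=0$ is a curve for a unique $j$. A \emph{cycle} is a finite nonempty collection of curves, with repetitions allowed. Its \emph{class} is the sum of the classes of its members in $H_2(M;\Z)$, and its \emph{genus} is the largest of their genera.

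The main example is the unit circle bundle $Y_X$ of $K_X$, with the Chern connection $\alpha_X$ and the tautological $2$-form $\Omega_X$. Since $-d\alpha_X=\omega_X$, this is a structure of twisted type with $\kappa=1$.

\begin{lem}\label{lem:minimal}
A curve $f$ for $(\alpha_X,\Omega_X)$ projects to a branched minimal Lagrangian immersion $\varphi:\Sigma\to X$.
\end{lem}
\begin{proof}
By \eqref{eq:standard}, $J$ is orthogonal for the K\"ahler metric and its complex lines are Lagrangian. So $\varphi$ is nonconstant, weakly conformal and Lagrangian. Where $d\varphi\neq0$, the unit section $f$ of $\varphi^*K_X$ restricts to a positive real form on the tangent planes, so it is the Lagrangian angle. Its covariant derivative is, up to a constant factor, the mean curvature $1$-form times $f$ \cite{Br}. Thus $f^*\alpha_X=0$ says that the mean curvature vanishes. The tension field of $\varphi$ then vanishes everywhere by continuity.
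\end{proof}

For any structure, extend $J$ to $Y\times\R$ by $J\partial_x=R$, where $x$ is the coordinate on $\R$. If $(f,x):\Sigma\to Y\times\R$ is $J$-holomorphic, then $f^*\alpha=*dx$, and $f^*\omega=0$ by anti-invariance. So $x$ is harmonic, and hence constant. Curves are therefore the same as closed $J$-holomorphic curves in $Y\times\R$, up to translation. We use two standard facts about closed $J$-holomorphic curves.

The first is Gromov's compactness theorem \cite{Gr,Hu,IS}. Suppose that almost complex structures $J_i$ converge smoothly to $J$, and that a sequence of closed $J_i$-holomorphic curves has bounded genus and area and lies in a compact set. Then a subsequence converges to a nodal $J$-holomorphic curve. The convergence is smooth away from finitely many points of the limit, and it preserves area and homology class. The genera of the components obey the same bound. Moreover, the areas of nonconstant closed curves in the compact set are bounded below. No taming form is needed here. We always separate the components of the limit and discard the constant ones, so that a limit of cycles is a cycle.

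The second is that every nonconstant closed $J$-holomorphic curve is a branched cover of a \emph{simple} one \cite[\S2.5]{MS}. For a simple curve $f$, the points $x$ with $df(x)\neq0$ and $f^{-1}f(x)=\{x\}$ form a dense open set. In the twisted type we apply this in $Y\times\R$. In the closed type $J$ descends to $M$, and we apply it to the projection to $M$. The resulting simple curve in $M$ lifts to a curve in $M\times\R/(\ell/d)\Z$, where $d$ is the degree of the cover, because the periods of $\lambda$ on it lie in $(\ell/d)\Z$. Thus in the closed type ``simple'' always refers to the projection to $M$, and simple curves are considered for all rational $\ell$.

We call a cycle \emph{immersed} if the simple curves underlying its members are immersions.

\subsection{The linearised equation.}
In both types $\iota_Rd\mu=\kappa\tau$. Wedging with $\omega$ is an isomorphism from horizontal $1$-forms to horizontal $3$-forms, so
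\[
d\mu=\kappa\,\alpha\wedge\tau+\eta\wedge\omega
\]
for a horizontal $1$-form $\eta$, which is zero in the closed type. Given a curve $f$, define operators on $1$-forms and functions on $\Sigma$ by
\[
\caQ\beta=d(\rho*\beta-b\beta)+f^*\eta\wedge\beta,\qquad Pu=\caQ\,du-\kappa u\,f^*\tau.
\]
Their coefficients are smooth and $P$ is elliptic, even where $df$ vanishes.

\begin{lem}\label{lem:linear}
Consider a first order variation of $S$, with $\dot\alpha=-\gamma$, and a vector field $V$ along $f$, under which $f^*\alpha$ and $f^*\mu$ vanish to first order. Put $u=\alpha(V)$ and $\beta=\omega(V,df(\cdot))$. Then
\begin{equation}\label{eq:linear}
\beta=du-f^*\gamma,\qquad \caQ\beta-\kappa u\,f^*\tau=f^*\dot\mu.
\end{equation}
In particular $Pu=G$, where $G=\caQ f^*\gamma+f^*\dot\mu$.
\end{lem}
\begin{proof}
By Cartan's formula, the variation of $f^*\alpha$ is $-f^*\gamma+du-\beta$. By \eqref{eq:rho} we have $f^*\iota_V\mu=b\beta-\rho*\beta$. Since $f^*\alpha=f^*\omega=0$, we also have $f^*\iota_Vd\mu=\kappa u\,f^*\tau-f^*\eta\wedge\beta$. So the variation of $f^*\mu$ is $f^*\dot\mu-\caQ\beta+\kappa u\,f^*\tau$.
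\end{proof}

\begin{lem}\label{lem:P}
Regard $P$ as an operator $C^{2,1/2}\to C^{0,1/2}$ or $W^{2,4}\to L^4$. In the closed type, its kernel is the constants and its image is the space of $2$-forms of integral zero. In the twisted type it is invertible, and $|Pu|\le C\kappa f^*\tau$ implies $|u|\le C$.
\end{lem}
\begin{proof}
The operator has index zero, and $f^*\tau$ is nonnegative and not identically zero. The strong maximum principle gives the statements about kernels. In the closed type $Pu$ is exact, which identifies the image. In the twisted type, $Pu\geq0$ implies $u\le0$, and we apply this to $\pm u-C$.
\end{proof}

\section{Continuation of cycles.}\label{sec:cont}

\begin{lem}\label{lem:local}
Let $S_t$ be a path. An immersion $f$ which is a curve for $S_{t_0}$ belongs to a smooth family of curves for $S_t$, for $t$ near $t_0$.
\end{lem}
\begin{proof}
By Gray's theorem we may identify the contact structures $\ker\alpha_t$ near $f(\Sigma)$. By the Legendrian neighbourhood theorem, the Legendrian immersions near $f$ are then the $1$-jets $f_w$ of small functions $w$ on $\Sigma$. We must solve the second order equation $f_w^*\mu_t=0$. Its linearisation in $w$ is $-P$. In the closed type, $f_w^*\mu_t$ always has integral zero, because $\mu_t$ is closed and its class is constant. The claim follows from Lemma \ref{lem:P}, the Implicit Function Theorem and elliptic regularity.
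\end{proof}

We deform an immersed cycle by deforming its underlying simple curves and composing with the same branched covers, giving their domains the pulled back complex structures. In the closed type the result lifts to $Y$ by homotopy lifting. The class and genus do not change.

We next show that branch points of simple curves can be avoided. Three kinds of perturbation are needed.
\begin{enumerate}
\item[(P1)] In the closed type, replace $\lambda$ by $\lambda+p$, where $p$ is a $1$-form on $M$.
\item[(P2)] In the closed type, suppose that $M$ is a complex surface, $\omega$ is K\"ahler and $\Omega$ is holomorphic. Suppose that a cyclic group of odd order acts freely and holomorphically on $M$, multiplying $\Omega$ by a faithful character. Replace $\lambda$ by $\lambda+d^cp$, where $p$ is an invariant function.
\item[(P3)] In the twisted type, replace $\Omega$ by $e^{ip}\Omega$, where $p$ is a real function on $Y$.
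\end{enumerate}
In each case fix a Riemannian metric. Choose compactly supported perturbations $p_i$ with $\|p_i\|_{C^{i+3}}\le1$, whose span is dense for smooth convergence on compact sets. Let $\caP$ be the Banach space $\ell^1$, and identify $(c_i)\in\caP$ with the smooth perturbation $\sum c_ip_i$. In all our applications, perturbations which are small in $\caP$ take structures to structures of the same type, and we assume this below.

\begin{lem}\label{lem:generic}
Let $S_t$, $0\le t\le T$, be a path, and let $a(t)$ be a smooth function which is positive on $(0,T)$. Let $S_{t,p}$ be the perturbation of $S_t$ by $a(t)p$, of one of the three kinds. For a residual set of small $p\in\caP$, every simple curve for $S_{t,p}$ with $0<t<T$ is an immersion.
\end{lem}
\begin{proof}
Up to isomorphism, all closed Riemann surfaces belong to countably many smooth finite-dimensional families. So we may fix one such family, and fix $\ell$. Let $F(f,x,j,t,p)$ be the Cauchy--Riemann operator of $S_{t,p}$ on $W^{3,2}$ maps $(f,x):\Sigma\to Y\times\R$. It is a smooth section of a Banach bundle. At a zero, its derivative in the variables other than $p$ is Fredholm.

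We claim that for a residual set of $p$, the projection $\ker DF\to\caP$ is onto at every zero lying over $p$. Let $Z_d$ be the set of zeros at which the full derivative $DF$ has cokernel of dimension $d$. Near a point of $Z_d$, trivialise the bundle and let $\Pi$ be a projection onto the image of $DF$ at that point. Then $Z'=\{\Pi F=0\}$ is locally a manifold, and $Z'\to\caP$ is a Fredholm map. At nearby points of $Z_d$, the restriction of $\Pi$ to the image of $DF$ maps onto the image of $\Pi$ and has index zero. It is therefore injective, and so $TZ'=\ker DF$ at these points. Countably many such $Z'$ cover all the zeros, and the claim follows from the Sard--Smale theorem \cite{Sm}.

Fix such a $p$, and suppose that a simple curve has $df(x_0)=0$. Along an element $(V,\dot x,\dot\jmath,\dot t,\dot p)$ of $\ker DF$, the forms $f^*\omega$ and $f^*\mu$ vanish to first order, since they are pointwise bilinear in $df$ and $F$. The variation of $f^*\alpha$ is $*d\dot x$. So $\dot x$ is harmonic, and this variation vanishes too. Lemma \ref{lem:linear} now gives
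\[
Pu=\dot t\,G_0+G(\dot p),\qquad du(x_0)=0,
\]
where $G_0$ is fixed and $G$ is linear. The second equation holds because $\beta$ and $f^*\gamma$ vanish wherever $df$ does.

Since $W^{2,4}\subset C^1$, the formula $\Lambda(Pv)=dv(x_0)$ defines a continuous surjection $\Lambda$ from the image of $P$ in $L^4$ onto the plane $T^*_{x_0}\Sigma$. Choose a nonzero linear functional $l$ on this plane with $l(\Lambda G_0)=0$. By the claim, $l\circ\Lambda$ kills $G(\dot p)$ for every $\dot p\in\caP$. Represent $l\circ\Lambda$ by integration against a function $w\in L^{4/3}$. Away from $x_0$ we have $P^*w=0$, so $w$ is smooth there. By density,
\begin{equation}\label{eq:annihilate}
\int_\Sigma w\,G(\dot p)=0
\end{equation}
for every smooth compactly supported perturbation $\dot p$ of the given kind.

Let $\Sigma^*\subset\Sigma$ be the dense open set where $f$ is injective and immersive, in the sense described in Section \ref{sec:curves}. In case (P3), $G(\dot p)=a(t)(\dot p\circ f)f^*\tau$. So $w=0$ on $\Sigma^*$, and hence away from $x_0$. This contradicts $l\circ\Lambda\neq0$.

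In case (P1), $G(\dot p)=d((\rho*{}-b)f^*\gamma)$, where $f^*\gamma$ can be any $1$-form with compact support in $\Sigma^*$. The operator $\rho*{}-b$ is invertible, so \eqref{eq:annihilate} gives $dw=0$ on $\Sigma^*$. Then $w$ is constant away from $x_0$. Forms in the image of $P$ have integral zero, so again $l\circ\Lambda=0$.

In case (P2), let $\delta\neq1$ be an element of the group. The images of $f$ and $\delta\circ f$ in $M$ cannot share an open piece, for $\Omega$ is real and nonzero on the tangent planes of the first and is not real on those of the second. After shrinking $\Sigma^*$ to a smaller dense open set, $f$ therefore embeds it in the quotient of $M$, away from the rest of the curve. This embedded surface is totally real. By prescribing the normal derivative of $\dot p$ along it, we can make $f^*d^c\dot p$ equal to any $1$-form with compact support in $\Sigma^*$. We conclude as for (P1).
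\end{proof}

Applying the lemma to a constant path, with $a=1$, gives the same statement for a single structure.

\begin{prop}\label{prop:continue}
Let $S_t$, $0\le t\le T$, be a path whose simple curves are all immersions for $0<t<T$. Let $\Psi_t$ be a smooth family of positive functions on $M$, and for a cycle of $S_t$ let $\caF$ be the integral of $\Psi_t\tau_t$ over it. Consider only cycles of a fixed class and of genus at most $g_0$. Suppose $B$ is a smooth function on $[0,T]$ with these properties.
\begin{enumerate}
\item There is an immersed cycle for $S_0$ with $\caF\le B(0)$.
\item The cycles for $S_t$ with $\caF\le B(t)$ lie in a compact set independent of $t$.
\item When an immersed cycle for $S_t$ with $\caF=B(t)$ is deformed by Lemma \ref{lem:local}, we have $\dot\caF<\dot B(t)$.
\end{enumerate}
Then there is a cycle for $S_T$ with $\caF\le B(T)$.
\end{prop}
\begin{proof}
Consider the set of $t$ for which $S_t$ has a cycle with $\caF\le B(t)$. On the compact set in (2), a bound on $\caF$ bounds the area, and hence the number of members of the cycle. So this set of $t$ is closed, by Gromov compactness. Let $t_0$ be its maximum. If $t_0<T$, the cycle at $t_0$ can be taken to be immersed, by (1) if $t_0=0$ and by hypothesis otherwise. Lemma \ref{lem:local} and (3) then contradict maximality.
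\end{proof}

In the twisted type the required estimate always holds.

\begin{thm}\label{thm:twisted}
Let $S_t$, $0\le t\le1$, be a path of twisted type. If $S_0$ has an immersed cycle, then $S_1$ has a cycle in the same class.
\end{thm}
\begin{proof}
Perturb the path by Lemma \ref{lem:generic}, using (P3) and $a=t(1-t)$. Take $\Psi_t=1$. We show that $\dot\caF\le C\caF$ along every smooth family of curves, with $C$ depending only on the path. Proposition \ref{prop:continue} then applies, with $B(t)$ a multiple of $e^{(C+1)t}$.

Since $*f^*\gamma=-f^*(\gamma\circ J)$, the form $G$ in Lemma \ref{lem:linear} is the pullback of a smooth $2$-form on $Y$ which depends only on the path. So $|G|\le Cf^*\tau$, and Lemma \ref{lem:P} gives $|u|\le C$. Multiply $Pu=G$ by $u$ and integrate by parts:
\[
\int_\Sigma\rho|du|^2\le\int_\Sigma u\,f^*\eta\wedge du-\int_\Sigma uG
\le C\caF^{1/2}\Bigl(\int_\Sigma|du|^2\Bigr)^{1/2}+C\caF.
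\]
Hence $\int|du|^2\le C\caF$, and so $\int|\beta|^2\le C\caF$. Finally, $d\tau=-\kappa\,\alpha\wedge\mu+\eta'\wedge\omega$ for a horizontal $1$-form $\eta'$, and therefore
\[
\dot\caF=\int_\Sigma f^*\dot\tau-\int_\Sigma f^*\eta'\wedge\beta\le C\caF.\qedhere
\]
\end{proof}

The rest of the paper produces cycles to which this theorem can be applied.

\section{The pluricanonical cover.}\label{sec:cover}

\subsection{The geometry of the end.}
The bundle $K_X$ is ample. Let $m$ be a large odd integer, and let $\Theta$ be a holomorphic section of $K_X^m$ which vanishes transversally along a smooth connected curve $D$. Put
\[
\hat X=\{\xi\in K_X:\xi^m=\Theta\},\qquad W=\hat X\setminus D,\qquad n=m+1,
\]
where $D$ is identified with $\{\xi=0\}$. Then $\hat X$ is a smooth connected surface, and the projection $\pi:W\to X\setminus D$ is an unramified cyclic cover of degree $m$.

The tautological $2$-form on $K_X$ restricts to a holomorphic $2$-form $\sigma$ on $\hat X$. In coordinates with $\Theta=x(dx\wedge dw)^m$, we have $\xi=y\,dx\wedge dw$ with $y^m=x$, and $\sigma=my^{n-1}dy\wedge dw$. The form $\sigma$ has no zeros on $W$, and the deck group multiplies it by a faithful character. Define deck invariant functions on $W$ by
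\[
r=|\xi|,\qquad\psi=-\log r,\qquad\Phi=r^{-2n}=e^{2n\psi}.
\]
Then $dd^c\psi=\pi^*\omega_X$, so $dd^c\Phi$ is a K\"ahler form. Thus $(d^c\Phi,z\sigma)$ is a structure of closed type for each $z\in\C^\times$.

Let $N$ be the normal bundle of $D$ in $\hat X$. The leading terms of $r$ and $\sigma$ along $D$ are a Hermitian norm $r_0$ on $N$ and a holomorphic $2$-form $\sigma_0$ on the total space of $N$, homogeneous of degree $n$. The local formula shows that $\sigma_0$ is the pullback of a nowhere vanishing holomorphic $2$-form under
\[
q:N\to N^{\otimes n},\qquad y\mapsto y^n.
\]
Put $\psi_0=-\log r_0$ and $\Phi_0=r_0^{-2n}$, and write $d_0^c$ for the operator $d^c$ of $N$. Then $dd_0^c\psi_0=\omega_D$, the pullback of $\omega_X|_D$.

Identify neighbourhoods of $D$ in $\hat X$ and in $N$ by a diffeomorphism which induces the identity on $D$ and on its normal bundle. Fix a metric $g_c$ on $W$ which near $D$ is the Hermitian metric of $\omega_D+d\psi_0\wedge d_0^c\psi_0$. It has a cylindrical end, on which the dilations $\delta_\eps$ of $N$ act by translations. Until further notice, norms on $W$ refer to $g_c$, as do the spaces $\caP$.

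The functions $w\circ\delta_\eps$ and $\eps^{-1}y\circ\delta_\eps$ extend smoothly to $\eps=0$, where they become holomorphic coordinates on $N$. So the two complex structures differ by $O(r)$, and
\begin{equation}\label{eq:asymptotic}
d_0^c\Phi_0-d^c\Phi=O(r\Phi),\qquad \sigma_0-\sigma=d\zeta,\qquad\zeta=O(r^{n+1}),
\end{equation}
with the same bounds on all derivatives. Here $\zeta$ is the primitive of $\sigma_0-\sigma=O(r^{n+1})$ obtained by integrating along rays from $D$. It is smooth across $D$ and vanishes there.

\subsection{Conical paths.}
\begin{defn}
A path $(\lambda_t,\tau_t+i\mu_t)$ of closed type on $W$ is \emph{conical} if the triples $(\omega_t/\Phi,\tau_t/r^n,\mu_t/r^n)$ are bounded and uniformly definite, and
\[
\dot\lambda_t=O(\Phi),\qquad\dot\tau_t=O(r^n),\qquad\dot\mu_t=d\zeta_t\ \text{ with }\ \zeta_t=O(r^n).
\]
\end{defn}
The constant path $(d^c\Phi,z\sigma)$ is conical. Small perturbations of the kinds (P1) and (P2) keep a path conical. So does concatenation, after a reparameterisation.

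\begin{lem}\label{lem:confine}
Along a conical path, a curve whose projection passes through $x\in W$ satisfies $\int\Phi\tau\ge c\,r(x)^{-n}$. Thus cycles with bounded $\int\Phi\tau$ stay in a compact set.
\end{lem}
\begin{proof}
The metric $g_c$ has bounded geometry. On a ball of small fixed radius about $x$, the closed form $r(x)^{-n}\tau$ is bounded and tames $J$, with uniform constants. By the monotonicity lemma \cite[\S4.3]{Si}, the part of the curve in this ball has area at least $c$. On that part, $\Phi\tau$ is at least $c\,r(x)^{-n}$ times the area form.
\end{proof}

\begin{prop}\label{prop:conical}
Let $S_t$, $0\le t\le1$, be a conical path. If $S_0$ has an immersed cycle, then $S_1$ has a cycle in the same class.
\end{prop}
\begin{proof}
Perturb the path using (P1) and $a=t(1-t)$, and let $\caF=\int\Phi\tau$. By Lemma \ref{lem:confine} and Proposition \ref{prop:continue}, it is enough to show that $\dot\caF\le C\caF$. We omit $f^*$ from the notation.

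Write $d\Phi\wedge\tau=\eta'\wedge\omega$, so that $\eta'=O(r^n)$. The function $\rho$ is comparable to $r^n/\Phi$, we have $|b|\le C\rho$, and the $g_c$-area form of a curve is comparable to $r^{-n}\tau$. With $\gamma=\dot\lambda$, it follows that
\[
\int_\Sigma\rho|\gamma|^2+\rho^{-1}|\zeta_t|^2+\rho^{-1}|\eta'|^2\le C\caF.
\]
By \eqref{eq:linear}, the form $\rho*\beta-b\beta-\zeta_t$ is closed, while $\beta+\gamma=du$ is exact. Therefore
\[
\int_\Sigma(\beta+\gamma)\wedge(\rho*\beta-b\beta-\zeta_t)=0,
\]
and the Cauchy--Schwarz inequality gives $\int\rho|\beta|^2\le C\caF$. Hence
\[
\dot\caF=\int_\Sigma\Phi\dot\tau-\int_\Sigma\eta'\wedge\beta\le C\caF.\qedhere
\]
\end{proof}

The starting point for these deformations is provided by the next proposition. Its proof occupies Section \ref{sec:initial}.

\begin{prop}\label{prop:initial}
There is a nonempty open cone $\caC\subset H_2(W;\R)$ with the following property. If $A\in H_2(W;\Z)$ has image in $\caC$, then there is $z\in\C^\times$ such that, for every sufficiently large integer $k$, some structure with an immersed cycle of class $kA$ is joined to $(d^c\Phi,z\sigma)$ by a conical path.
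\end{prop}

\section{Exact special Lagrangian surfaces.}\label{sec:exact}

\begin{thm}\label{thm:exact}
Let $A$, $z$ and $k$ be as in Proposition \ref{prop:initial}. There is a deck invariant K\"ahler potential $\Psi$ on $W$, with $\Psi-\Phi$ bounded in $C^2$, such that $(d^c\Psi,z\sigma)$ has a cycle of class $kA$ whose members are immersions on which $d^c\Psi$ is exact.
\end{thm}
\begin{proof}
Put $\tau=\Re(z\sigma)$. By Lemma \ref{lem:generic} and (P2), choose $\Psi=\Phi+p$, with $p$ small, so that all simple curves for $(d^c\Psi,z\sigma)$ are immersions. Propositions \ref{prop:initial} and \ref{prop:conical} give a cycle of class $kA$ for this structure, and it is immersed. Let $g_0$ be its genus and $\caF_0$ the value of $\int\Psi\tau$ on it. From now on all cycles have class $kA$ and genus at most $g_0$.

It suffices to find a cycle on which $d^c\Psi$ is exact. Its periods then vanish on the underlying simple curves as well, and we take these, repeated according to their multiplicities. Suppose that there is no such cycle.

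Let $\Psi'=\Psi+p'$ with $p'\in\caP$ small. The almost complex structure on $W$ determined by $(e^td^c\Psi',z\sigma)$ does not depend on $t$. Let $\rho'$ be the function in \eqref{eq:rho} for $t=0$. For a cycle $\{f_i\}$ of any of these structures, put
\[
\caE=\sum_i\inf_u\int_{\Sigma_i}\rho'\,|f_i^*d^c\Psi'-du|^2.
\]
We claim that there is $\delta>0$ such that
\begin{equation}\label{eq:gap}
\caE\ge\delta\quad\text{whenever}\quad\|p'\|\le\delta\ \text{ and }\ \int\Psi'\tau\le\caF_0.
\end{equation}
If not, take a sequence of such cycles with $p'\to0$ and $\caE\to0$. By Lemma \ref{lem:confine}, their projections to $W$ subconverge in Gromov's sense. The first homology of each component of the limit is generated by embedded loops with annular neighbourhoods on which the convergence is smooth. On such an annulus, the period of a closed form is bounded by a multiple of its $L^2$ norm. So all periods of $d^c\Psi$ vanish on the limit. The limit therefore lifts to a cycle of the kind we have excluded. This proves \eqref{eq:gap}.

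Now put $T=4\caF_0/\delta$, and consider the path
\[
S_t=(e^td^c\Psi_t,z\sigma),\qquad\Psi_t=\Psi+t(T-t)p'',\qquad0\le t\le T.
\]
Here $p''$ is given by Lemma \ref{lem:generic} and may be taken as small as we like. Let $\caF=\int\Psi_t\tau$. We compute $\dot\caF$ along a family of immersions $f$, using the notation above with $\Psi'=\Psi_t$.

Put $\beta'=e^{-t}\beta=f^*\iota_Vdd^c\Psi_t$. Since $b=0$ and $\dot\mu=0$, equations \eqref{eq:linear} become
\[
\beta'=d(e^{-t}u)-f^*d^c(\Psi_t+\dot\Psi_t),\qquad d(\rho'*\beta')=0.
\]
Let $\Pi$ be the orthogonal projection onto the complement of the exact forms, for the $L^2$ inner product with weight $\rho'$. These equations say that
\[
\beta'=-\Pi f^*d^c(\Psi_t+\dot\Psi_t).
\]
We also have $\dot\caF=\int\dot\Psi_t\tau+\int f^*\iota_V(d\Psi_t\wedge\tau)$, and only the normal part of $V$ contributes. At a point, choose coordinates in which $dd^c\Psi_t$ and $z\sigma$ have the form \eqref{eq:standard} and the tangent plane is $\R^2$. For $V=\sum v_j\partial_{y_j}$,
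\[
f^*\iota_V\tau=0,\qquad\beta'=-\sum_jv_j\,dx_j,\qquad f^*d^c\Psi_t=-\sum_j\frac{\partial\Psi_t}{\partial y_j}\,dx_j.
\]
So the second integrand is $\rho'\beta'\wedge*f^*d^c\Psi_t$, and
\[
\dot\caF=-\|\Pi f^*d^c\Psi_t\|^2-\langle\Pi f^*d^c\dot\Psi_t,f^*d^c\Psi_t\rangle+\int_\Sigma\dot\Psi_t\tau.
\]
Sum this over the simple curves underlying an immersed cycle with $\caF\le\caF_0$, with multiplicities. The first terms add up to at most $-\caE$. Such cycles lie in a compact set and have bounded area, so the other terms add up to at most $\delta/4$ when $p''$ is small. By \eqref{eq:gap}, $\dot\caF\le-3\delta/4$.

Proposition \ref{prop:continue} now applies with $B(t)=\caF_0-\delta t/2$. It gives a cycle with $\caF\le B(T)<0$, which is absurd.
\end{proof}

\section{Construction of the initial surface.}\label{sec:initial}

In this section we prove Proposition \ref{prop:initial}. We use the identifications $H^2(\hat X,D)=H^2_c(W)=H_2(W)$.

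\subsection{A structure which is branched along $D$.}
\begin{lem}\label{lem:model}
There is a nonempty open cone $\caC\subset H_2(W;\R)$ such that each $A\in\caC$ admits a number $z\in\C^\times$ and a structure $(\lambda_1,\tau+i\mu_1)$ of closed type on $W$ with these properties.
\begin{enumerate}
\item[(a)] $\tau\wedge d\lambda_1=\tau\wedge\mu_1=0$.
\item[(b)] Near $D$, $\lambda_1=d_0^c\Phi_0$ and $\tau+i\mu_1=z\sigma_0$.
\item[(c)] The class of $\tau/2\pi$ in $H^2(\hat X,D;\R)$ is $A$.
\item[(d)] The linear path from this structure to $(d^c\Phi,z\sigma)$ is conical.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi$ be a cutoff function of $r_0/\eps$, equal to $1$ for $r_0\le2\eps$ and to $0$ for $r_0\ge3\eps$. Put
\[
\sigma'=\sigma+d(\chi\zeta),\qquad\lambda'=d^c\Phi+\chi(d_0^c\Phi_0-d^c\Phi).
\]
The $4$-forms $\sigma'\wedge\sigma'$ and $d\lambda'\wedge\sigma'$ vanish outside $\{2\eps\le r_0\le3\eps\}$, by type. By \eqref{eq:asymptotic} they are $O(\eps r^{2n})$ and $O(\eps\Phi r^n)$ respectively, together with their derivatives. The first has integral $\int_{\hat X}\sigma\wedge\sigma=0$. Up to sign, the integral of the second is that of $d_0^c\Phi_0\wedge\sigma_0$ over $\{r_0=\eps\}$. This vanishes, because rotation of the fibres multiplies the integrand by a nontrivial character. The regions $\{\eps<r_0<4\eps\}$ are connected and mutually isometric. So both $4$-forms have primitives with compact support in this region which obey the same bounds.

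The linear map $H^2_c(W;\R)\to\C$ given by pairing with $\sigma$ sends $[\Re(z\sigma)]$ to $\frac12\bar z\int\bar\sigma\wedge\sigma$. Hence $H^2_c(W;\R)$ is the direct sum of the plane of these classes and the kernel of the map. Represent the kernel by a finite-dimensional space $E$ of closed compactly supported forms. For $\delta\in E$, the forms $\sigma'\wedge\delta$ and $d\lambda'\wedge\delta$ have integral zero. Choose compactly supported primitives for them which depend linearly on $\delta$.

For $|z|=1$ and small $\delta\in E$, put $\tau=\Re(z\sigma')+\delta$. Combining the primitives above gives compactly supported $3$-forms $\nu_1$, $\nu_2$ with
\[
\tau\wedge d\lambda'=d\nu_1,\qquad\tau\wedge\Im(z\sigma')=d\nu_2.
\]
Define $1$-forms $\gamma_j$ by $\gamma_j\wedge\tau=\nu_j$, and set
\[
\lambda_1=\lambda'-\gamma_1,\qquad\mu_1=\Im(z\sigma')-d\gamma_2.
\]
Then (a) and (b) hold. Uniformly in $z$, the triple $(d\lambda_1/\Phi,\tau/r^n,\mu_1/r^n)$ differs from the corresponding triple for $(d^c\Phi,z\sigma)$ by at most $C\eps+C_\eps|\delta|$. So (d) holds if we fix $\eps$ small and then restrict $\delta$ to a small open ball.

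Let $\caC$ consist of the positive multiples of the classes $[\tau]$ so obtained. It is an open cone. Multiplying $\tau$, $\mu_1$ and $z$ by a positive constant gives (c).
\end{proof}

Fix $A\in H_2(W;\Z)$ with image in $\caC$, and fix this structure. If $h$ is a function with $h',h''>0$, then
\[
dd_0^ch(\psi_0)=h'\omega_D+h''\,d\psi_0\wedge d_0^c\psi_0
\]
is a K\"ahler form on $N\setminus D$. Choose such an $h$ which equals $e^{2n\psi_0}$ until we are inside the region where (b) holds, and which equals $C(\psi_0+e^{-2n\psi_0})$ plus a constant for large $\psi_0$. Let $\lambda_2$ be obtained from $\lambda_1$ by replacing $d_0^c\Phi_0$ with $d_0^ch(\psi_0)$, and put $\omega_2=d\lambda_2$. The triple $(\omega_2,\tau,\mu_1)$ is positive and still satisfies (a). Its almost complex structure $J$ is thus compatible with $\tau$. Let $g=\tau(\cdot,J\cdot)$.

Near $D$ we have $\omega_2=C(\omega_D+dd_0^cr_0^{2n})$, and $r_0^{2n}$ is the pullback by $q$ of the squared norm on $N^{\otimes n}$. So near $D$ the whole triple is the pullback by $q$ of a \emph{smooth} positive triple on a neighbourhood $U$ of the zero section $D\subset N^{\otimes n}$. We use the same letters for the objects on $U$. The completion of $(W,g)$ is $\hat X$, with cone angle $2\pi n$ along $D$. In $U$, the surface $D$ is Lagrangian for $\tau$.

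\subsection{Approximately holomorphic sections.}
For the rest of this section, norms, distances and volumes refer to $g_k=kg$, and constants are independent of $k$.

Let $(M,\tau,J,g)$ be an almost K\"ahler manifold, and $\caL$ a Hermitian line bundle with a connection of curvature $-i\tau$. A sequence of sections $s_k$ of $\caL^k$ is \emph{asymptotically holomorphic} if
\[
|s_k|+|\nabla s_k|+|\nabla^2s_k|\le C,\qquad|\bar\partial s_k|+|\nabla\bar\partial s_k|\le Ck^{-1/2}.
\]
We need the transversality theorem of Donaldson \cite{Do} and Auroux \cite{Au}. Its proof adds sections concentrated near the points where transversality is wanted, so $M$ need not be compact; see Mohsen \cite{Mo}.

\begin{thm}[Donaldson, Auroux]\label{thm:DA}
Let $s_k$ be asymptotically holomorphic, let $Z\subset M$ be a compact domain, and let $\eps>0$. Then there are $c>0$ and, for all large $k$, asymptotically holomorphic sections $t_k$ with $|t_k|+|\nabla t_k|\le\eps$, such that $|s_k+t_k|+|\nabla(s_k+t_k)|\ge c$ on $Z$.
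\end{thm}
Multiplication by a fixed cutoff function preserves asymptotic holomorphicity. So $t_k$ can be supported in any given neighbourhood of $Z$.

As in \cite{AGM}, we begin with a section concentrated along the Lagrangian $D\subset U$. Shrink $U$, and let $v$ be half the squared $g$-distance to $D$. Then $dd_J^cv=\tau$ at the points of $D$. By the relative Poincar\'e lemma, $\tau=d\theta$ with $\theta=d_J^cv+O(v)$. For the connection $d-ik\theta$ on the trivial bundle,
\[
\nabla e^{-kv}=-k\bigl(2\partial v+i(\theta-d_J^cv)\bigr)e^{-kv}.
\]
It follows that the sections $e^{-kv}$ are asymptotically holomorphic.

Let $\chi$ be a cutoff function with compact support in $U$, equal to $1$ near $D$. By (c), the compactly supported form $\tau-d\,q^*(\chi\theta)$ on $W$ represents $2\pi A$. So there is a Hermitian line bundle $\caL$ on $W$, trivialised near $D$ and with relative Chern class $A$, which has a connection of curvature $-i\tau$ equal to $d-iq^*\theta$ near $D$. Shrink $U$ so that this holds on $q^{-1}U$.

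Choose closed disc bundles $U_2\subset U_1\subset U$, each in the interior of the next. Apply Theorem \ref{thm:DA} in $U$ to $e^{-kv}$, with $Z=U_1$ and $\eps=1/2$. Cut the result off outside $U_1$, and pull it back to a section of $\caL^k$ on $W$. Now apply Theorem \ref{thm:DA} in $W$, with $Z$ the closure of $W\setminus q^{-1}U_2$. Take this second perturbation to vanish near $D$, and to be so small that the lower bound on $q^{-1}U_1$ survives.

For all large $k$ we obtain asymptotically holomorphic sections $s=s_k$ on $W$ with
\begin{equation}\label{eq:transverse}
|s|+|\nabla s|\ge c
\end{equation}
everywhere. On a fixed neighbourhood of $D$ they are pulled back from sections on $U$ which satisfy $|s-1|\le1/2$ along $D$.

The zero set $L=L_k$ is therefore a closed embedded surface in $W$, of class $kA$. The bounds on $s$ have the following standard consequences. The tangent planes of $L$ are within $O(k^{-1/2})$ of complex lines, and $\tau$ is positive on them. The second fundamental form of $L$ is bounded. There is a tubular neighbourhood of $L$ of fixed radius which is disjoint from $D$. Finally, $|s|\ge c\min(1,\dist(\cdot,L))$, so the integral of $1/|s|$ over a ball of fixed radius is bounded.

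\begin{lem}\label{lem:connected}
There is $R_0$ such that, for large $k$, every ball of radius $R_0$ in $\hat X$ meets $L$. For each $a$ there is $a'$ such that, for large $k$, any two points of $L$ at distance at most $a$ are joined by a path in $L$ of length at most $a'$.
\end{lem}
\begin{proof}
If either statement fails, take base points at which it fails and pass to a pointed limit. The sections converge in $C^1$ on compact sets, in suitable gauges, and their zeros are transverse. So it is enough to show that the zero set of every limit is nonempty and connected.

Suppose first that the distance from the base points to $D$ tends to infinity. The limit is a holomorphic section $s$ over $\C^2$, with $|s|=|F|e^{-|x|^2/4}$ for an entire function $F$. It obeys the same bounds as the $s_k$, including \eqref{eq:transverse}. Let $Z$ be its zero set. We adapt the Morse theoretic proof of the Lefschetz theorem, used in \cite{Do}. For generic $x_0$, the function
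\[
H=\log|s|+\tfrac18|x-x_0|^2
\]
is a Morse function on $\C^2\setminus Z$. Its Hessian has negative trace on each complex line. Every real hyperplane contains a complex line, so all critical points have index at least $2$.

We include $Z$ in every sublevel set of $H$. On $\{H\le t\}$, the norm $|s|$ decays like a Gaussian. By \eqref{eq:transverse}, it follows that $|\nabla H|\ge1$ on this set outside a compact subset. Thus, up to homotopy, each sublevel set is obtained from any lower one by attaching finitely many cells of dimension at least $2$. The union of the sublevel sets is $\C^2$, so each of them is nonempty and connected. For very negative $t$,
\[
Z\subset\{H\le t\}\subset\{|s|\le e^t\},
\]
and the last set lies in a tubular neighbourhood of $Z$. So $Z$ is a retract of $\{H\le t\}$, and is nonempty and connected.

Translates of $s$ subconverge to sections of the same kind. Hence the same argument shows that both statements of the lemma hold for $Z\subset\C^2$.

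Now suppose that the base points stay at bounded distance from $D$. Take the limit in $U$. We get a zero set $Z\subset\C^2$ as before, which is disjoint from the real plane $\Delta$ obtained as the limit of $D$. The limit in $\hat X$ is the preimage of $Z$ in the $n$-fold cyclic cover of $\C^2$ branched along $\Delta$. By the previous paragraph, every loop in $\C^2$ is followed within bounded distance by a loop in $Z$. Applying this to a large circle about $\Delta$ gives a loop in $Z$ which links $\Delta$ once. So the preimage of $Z$ is connected.
\end{proof}

\subsection{Making the surface Lagrangian.}
Let $\nu$ be either $k\omega_2$ or $k\mu_1$. This form is closed and anti-invariant, and
\[
|\nu|\le C,\qquad|\nabla\nu|\le Ck^{-1/2},\qquad\bigl|\,\nu|_L\bigr|\le Ck^{-1/2}.
\]
Since $L$ has diameter of order $k^{1/2}$, the last bound alone would not give a small primitive. The extra cancellation comes from $\nu\wedge\tau=0$.

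\begin{lem}\label{lem:primitive}
There is a smooth $1$-form $\beta$ on $L$ with $d\beta=\nu|_L$ and $|\beta|\le Ck^{-1/2}$.
\end{lem}
\begin{proof}
We first show that every Lipschitz function $\chi$ on $\hat X$ satisfies
\begin{equation}\label{eq:ambient}
\Bigl|\int_L\chi\nu\Bigr|\le Ck^{-1/2}\int_W\frac{|d\chi|}{|s|}.
\end{equation}
Away from $L$, write $\nabla s/s=d\log|s|+i\phi$. Then $d\phi=-k\tau$, and
\[
\phi=d_J^c\log|s|+O(k^{-1/2}/|s|).
\]
The form $\phi\wedge\nu$ is closed away from $L$. Apply Stokes' theorem outside thin tubes about $L$ and $D$. The tube about $D$ contributes nothing in the limit, because the forms are bounded there. We find
\[
2\pi\int_L\chi\nu=\pm\int_Wd\chi\wedge\phi\wedge\nu.
\]
The error term in $\phi$ contributes at most the right side of \eqref{eq:ambient}. For the main term, put $\nu'=\nu(\cdot,J\cdot)$. Since $\nu$ has type $(2,0)+(0,2)$ and there are no $(3,0)$-forms, $d_J^c\log|s|\wedge\nu=\pm d\log|s|\wedge\nu'$. After another integration by parts, the main term is
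\[
\pm\int_W\log|s|\;d\chi\wedge d\nu'.
\]
Here $|d\nu'|\le Ck^{-1/2}$ and $\bigl|\log|s|\bigr|\le C/|s|$. This proves \eqref{eq:ambient}.

Next we show that every smooth function $u$ on $L$ satisfies
\begin{equation}\label{eq:dual}
\Bigl|\int_Lu\nu\Bigr|\le Ck^{-1/2}\int_L|du|.
\end{equation}
Choose a maximal $1$-separated set $\{x_i\}$ in $\hat X$, and a uniformly Lipschitz partition of unity $\chi_i$ with supports in the balls $B(x_i,2)$. Let $L^i=L\cap B(x_i,R_0+5)$, and let $u_i$ be the mean of $u$ over $L^i$. By Lemma \ref{lem:connected}, $L^i$ lies in an intrinsic ball of $L$ of bounded radius. The curvature of $L$ is bounded, so the $L^1$ Poincar\'e inequality holds on these balls with a uniform constant \cite{Bu}. Thus, for a fixed $R_1$,
\[
\int_{L^i}|u-u_i|\le CE_i,\qquad E_i=\int_{L\cap B(x_i,R_1)}|du|.
\]
The balls have bounded overlap, so $\sum E_i\le C\int_L|du|$. If the supports of $\chi_i$ and $\chi_j$ meet, then $L^i\cap L^j$ contains $L\cap B(x_i,R_0+1)$, which has area at least $c$. So $|u_i-u_j|\le C(E_i+E_j)$. The function $\chi=\sum u_i\chi_i$ therefore satisfies
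\[
\int_L|u-\chi|+\int_W\frac{|d\chi|}{|s|}\le C\int_L|du|.
\]
Now \eqref{eq:dual} follows from \eqref{eq:ambient} and the pointwise bound on $\nu|_L$.

By \eqref{eq:dual} and the Hahn--Banach theorem, there is a measurable $1$-form $\beta$ with $|\beta|\le Ck^{-1/2}$ and $d\beta=\nu|_L$ in the weak sense. It is the sum of a smooth primitive of $\nu|_L$ and the differential of a Lipschitz function. Mollifying that function at a small enough scale makes $\beta$ smooth and at most doubles the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:initial}]
Let $\beta_1$ and $\beta_2$ be the primitives given by Lemma \ref{lem:primitive} for $k\omega_2$ and $k\mu_1$. Adding an arbitrarily small closed form to $\beta_1$, we may assume that the closed form $\lambda_2|_L-\beta_1/k$ has rational periods.

Let $\mathrm{pr}$ be the projection onto $L$ of its tubular neighbourhood of fixed radius. Let $\chi$ be a cutoff function supported there, equal to $1$ near $L$. Both have bounded derivative. The forms $\gamma'_j=k^{-1}\chi\,\mathrm{pr}^*\beta_j$ have compact support in $W$, and
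\[
|d\gamma'_j|_g=|d\chi\wedge\mathrm{pr}^*\beta_j+\chi\,\mathrm{pr}^*d\beta_j|_{g_k}\le Ck^{-1/2}.
\]
The triple $(\omega_2,\tau,\mu_1)$ is uniformly definite for $g$. So for large $k$,
\begin{equation}\label{eq:firstpath}
\bigl(\lambda_2-(1-t)\gamma'_1,\ \tau+i(\mu_1-(1-t)d\gamma'_2)\bigr),\qquad0\le t\le1,
\end{equation}
is a path of closed type. At $t=0$, the forms $\omega$ and $\mu$ vanish on $L$, and the periods of $\lambda$ on $L$ lie in $\ell\Z$ for some rational $\ell>0$. Thus $L$ lifts to an immersed cycle of class $kA$.

It remains to restore the conical end. With $k$ now fixed, replace $h$ by a function $\tilde h$ with $\tilde h',\tilde h''>0$. We take $\tilde h$ to agree with $h$ until beyond the supports of the $\gamma'_j$, and to equal $e^{2n\psi_0}$ plus a constant for large $\psi_0$. Follow the path \eqref{eq:firstpath} with this modification. Then interpolate linearly from $\tilde h$ to $e^{2n\psi_0}$, arriving at $(\lambda_1,\tau+i\mu_1)$. Both of these paths agree with $(\lambda_1,\tau+i\mu_1)$ outside a compact set, so they are conical. Finish with the path of Lemma \ref{lem:model}(d).
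\end{proof}

\section{Minimal Lagrangian cycles.}\label{sec:main}

Exactness is what allows us to pass from $W$ to the circle bundle $Y_X$.

\begin{prop}\label{prop:transfer}
Let $A$ and $k$ be as in Proposition \ref{prop:initial}. There is a smooth function $v$ on $X$, with $\omega_X+dd^cv>0$, such that the structure $(\alpha_X-d^cv,\Omega_X)$ has an immersed cycle of class $k\pi_*A$.
\end{prop}
\begin{proof}
Take the potential $\Psi$ and the immersions given by Theorem \ref{thm:exact}. Since $dd^c\Phi$ grows like $\Phi$ and $\Psi-\Phi$ is bounded in $C^2$, we can cut off $\Psi-\Phi$ far out along the end and keep $\Psi$ strictly plurisubharmonic. So we may assume that the surfaces lie in $\{\psi<\psi_1\}$, and that $\Psi=e^{2n\psi}$ on $\{\psi\ge\psi_1\}$, for some constant $\psi_1$.

By exactness, each immersion lifts to a Legendrian immersion $f$ into $W\times\R$, with contact form $da-d^c\Psi$. In the notation of Lemma \ref{lem:local}, consider the equation
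\[
f_w^*\Im\bigl(e^{i(\eps a+\theta)}z\sigma\bigr)=0
\]
for a function $w$ and a real number $\theta$. At $\eps=0$ it has the solution $(w,\theta)=(0,0)$. The linearisation there is $(w,\theta)\mapsto-Pw+\theta f^*\Re(z\sigma)$, which is onto by Lemma \ref{lem:P}. So there is a small smooth solution for every small $\eps>0$. Put $\vartheta=\eps a+\theta+\arg z$. We obtain an immersion into $\{\psi<\psi_1\}\times\R$ along which
\begin{equation}\label{eq:twist}
d\vartheta=\eps\,d^c\Psi,\qquad\Im(e^{i\vartheta}\sigma)=0,\qquad\Re(e^{i\vartheta}\sigma)>0.
\end{equation}

Choose one $\eps$ which works for all the immersions and satisfies $2n\eps e^{2n\psi_1}<1$. Extend $\eps\Psi$ from $\{\psi\le\psi_1\}$ to the rest of $W$ as a smooth, increasing, convex function of $\psi$ whose slope is eventually $1$. Write the extension as $\psi+v$. Then $v$ is deck invariant and constant near $D$. So it is a smooth function on $X$, and $\omega_X+dd^cv>0$.

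The map $W\times\R\to Y_X$, $(\xi,\vartheta)\mapsto e^{i\vartheta}\xi/|\xi|$, is a local diffeomorphism. Since $\xi$ is locally a holomorphic section of $K_X$ of norm $e^{-\psi}$, it pulls $\alpha_X$ back to $d\vartheta-d^c\psi$. It pulls $\Omega_X$ back to $e^{i\vartheta}\sigma/r$. By \eqref{eq:twist}, our immersions become curves for $(\alpha_X-d^cv,\Omega_X)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $(X,\omega_X)$ be a compact K\"ahler--Einstein surface of negative scalar curvature. Then $X$ admits branched minimal Lagrangian immersions of closed Riemann surfaces. A class in $H_2(X;\Z)$ is a finite sum of classes of such immersions if and only if $[\omega_X]$ vanishes on it.
\end{thm}
\begin{proof}
The condition is clearly necessary. Let $\mathcal G\subset H_2(X;\Z)$ be the set of finite sums of classes of such immersions. Reversing the orientation of a minimal Lagrangian gives another one, so $\mathcal G$ is a subgroup.

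Let $A$, $k$ and $v$ be as in Proposition \ref{prop:transfer}. The forms $\omega_X+(1-t)dd^cv$ are K\"ahler, so
\[
(\alpha_X-(1-t)d^cv,\ \Omega_X),\qquad0\le t\le1,
\]
is a path of twisted type. By Theorem \ref{thm:twisted}, the structure $(\alpha_X,\Omega_X)$ has a cycle of class $k\pi_*A$. Cycles are nonempty, so Lemma \ref{lem:minimal} gives the first assertion. It also shows that $k\pi_*A\in\mathcal G$.

This holds for all large $k$. Subtracting two consecutive multiples gives $\pi_*A\in\mathcal G$. The integral classes lying over an open cone generate $H_2(W;\Z)$, so $\pi_*H_2(W;\Z)\subset\mathcal G$.

Now let $A'\in H_2(X;\Z)$ satisfy $[\omega_X]\cdot A'=0$, so that $D\cdot A'=0$. Since $D$ is connected, there is an exact sequence
\[
H_2(X\setminus D;\Z)\longrightarrow H_2(X;\Z)\xrightarrow{\ \cdot D\ }\Z.
\]
Thus $A'$ comes from $X\setminus D$. Its transfer to $W$ projects to $mA'$, and so $mA'\in\mathcal G$. The whole construction can be repeated with $m+2$ in place of $m$, giving $(m+2)A'\in\mathcal G$. These two odd numbers are coprime, and therefore $A'\in\mathcal G$.
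\end{proof}

We return to the setting of \cite{LM}. For a torsion-free cocompact lattice $\Gamma\subset PU(2,1)$, the Toledo invariant of a class in $H_2(\Gamma;\Z)$ is a fixed multiple of its pairing with the K\"ahler class of $\CH^2/\Gamma$.

\begin{cor}
Let $\Gamma\subset PU(2,1)$ be a torsion-free cocompact lattice. Every class in $H_2(\Gamma;\Z)$ of Toledo invariant zero has the form $\sum_i(\varrho_i)_*[\Sigma_i]$, where each $\Sigma_i$ is a closed Riemann surface of genus at least $2$, and each $\varrho_i:\pi_1\Sigma_i\to\Gamma$ admits an equivariant branched minimal Lagrangian immersion $\tilde\Sigma_i\to\CH^2$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to $\CH^2/\Gamma$ and lift to universal covers. The induced metrics have negative curvature by the Gauss equation, and their cone angles at the branch points exceed $2\pi$. So the genera are at least $2$, by the Gauss--Bonnet formula.
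\end{proof}

\begin{rem}\label{rem:torus}
Theorem \ref{thm:main} fails for zero scalar curvature. On $\R^4/\Z^4$, choose a primitive class $A$ with $A\cdot A<0$. Let $\omega$ be a generic constant symplectic form which vanishes on $A$ and induces the given orientation, and choose a compatible flat K\"ahler metric. The only integral classes on which $\omega$ vanishes are the multiples of $A$. A closed branched minimal Lagrangian would have constant Lagrangian angle, so by \eqref{eq:standard} it would be holomorphic for another constant complex structure with the same orientation. Its class would be nonzero and, by intersecting with a translate, of nonnegative square. So this torus contains no closed minimal Lagrangian, although its Lagrangian homology is infinite cyclic.
\end{rem}

\end{document}
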